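\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\ta}{\theta}
\newcommand{\s}{\sigma}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\E}{\mathcal E}
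\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ff}{\mathbf f}
\newcommand{\rr}{\mathbf r}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Var}{\operatorname{Var}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The periodic fractional Landau--Lifshitz equation]{Global well-posedness for the periodic fractional Landau--Lifshitz equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the undamped fractional Landau--Lifshitz equation $\dt u=u\times(-\dx^2)^su$ for maps from the circle to the sphere. It connects two integrable models, half-wave maps ($s=\frac12$) and Schr\"odinger maps ($s=1$). For every $\frac12<s<1$, we prove that smooth initial data of any size generate unique global smooth solutions, whose Sobolev norms grow at most exponentially. The proof combines an iterated gauge transform with bilinear $L^2$ estimates for frequency projections that move with the solution.
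\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the fractional Landau--Lifshitz equation, also called the $s$-Schr\"odinger map equation, on $\T=\R/2\pi\Z$:
\begin{equation}\label{LL}
\left\{\begin{aligned}
&\dt u=u\times(-\dx^2)^su,\\
&u|_{t=0}=u_0,
\end{aligned}\right.
\end{equation}
where $u:\R\times\T\to\Sp\subset\R^3$. It describes a ring of classical spins whose exchange interaction decays like $|x-y|^{-1-2s}$. The case $s=1$ is the Schr\"odinger map equation, and the case $s=\frac12$ is the half-wave maps equation.

Smooth solutions conserve the energy
\[
E(u)=\frac12\int_\T\big|(-\dx^2)^{s/2}u\big|^2dx .
\]
The scale-invariant Sobolev norm is that of $\dot H^{1/2}$, so the energy is subcritical when $s>\frac12$. This suggests that smooth solutions are global in that range. However, \eqref{LL} is quasilinear, and the classical energy method needs far more regularity than $E$ controls.

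Both endpoints have additional structure. For $s=1$, global regularity follows from a higher conservation law; see Sulem--Sulem--Bardos \cite{SSB} and, for the circle, Ding--Wang \cite{DW}. For $s=\frac12$, G\'erard and Lenzmann found a Lax pair \cite{GL1} and used it to construct a global flow on $H^{1/2}(\T;\Sp)$ \cite{GL2}. No such structure is known for $\frac12<s<1$. Global weak solutions of fractional Landau--Lifshitz equations were constructed by Guo--Zeng \cite{GZ} and Pu--Guo \cite{PG}. The recent well-posedness results of Dughayshim \cite{D} and Dughayshim--Schikorra \cite{DS} concern Euclidean spaces of higher dimension; see also \cite{DRS} for a model equation. We know of no earlier global regularity theorem for \eqref{LL} on the circle for any $s$ between the endpoints. Our result covers the whole range.

\begin{theorem}\label{THM}
Let $\frac12<s<1$. For every $u_0\in C^\infty(\T;\Sp)$, the problem \eqref{LL} has a unique solution $u\in C^\infty(\R\times\T;\Sp)$. It depends continuously on $u_0$ in the $C^\infty$ topology, locally uniformly in time. Moreover, for every integer $\s\geq\s_0(s)$ there is $C=C(s,\s,E(u_0))$ such that
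\begin{equation}\label{growth}
\|u(t)\|_{B^\s_{2,\infty}}\leq Ce^{C|t|}\|u_0\|_{B^\s_{2,\infty}},\qquad t\in\R .
\end{equation}
\end{theorem}

Let us describe the proof. Rescale a large frequency $N$ to $1$. The waves at this frequency then have size $\eps=N^{-(s-1/2)}$, the circle has length $2\pi N$, and we need to control the solution for a time of order $N^{2s}$. There are three difficulties.

The first is that $N^{2s}$ is an arbitrarily large power of $\eps^{-1}$ when $s$ is close to $\frac12$. Waves with different frequencies can be controlled by interaction Morawetz estimates, as in Planchon--Vega \cite{PV} and Colliander--Grillakis--Tzirakis \cite{CGT}. We use these estimates uniformly under translations, following Ifrim and Tataru \cite{IT1,IT2}. However, the self-interaction of a wave packet in \eqref{LL} is focusing, and so it need not decay. For focusing flows, the method of \cite{IT2} reaches the time $\eps^{-8}$, which here corresponds to $s\geq\frac23$. To go further, we cut frequency space only at points near which there is little mass at every scale. We select these points by touching a convex function with parabolas, as in the Alexandrov--Bakelman--Pucci argument \cite{CC}. The cuts move in time. Since self-interactions conserve both mass and momentum, only transversal interactions can move them. Their total motion is estimated on average, in the spirit of the lazy leader algorithm of Kalai--Vempala \cite{KV}.

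The second difficulty is the low-frequency part of $u$, which is not close to a constant. We remove it with a moving frame, as in \cite{Ha,CSU}, and use Holstein--Primakoff coordinates \cite{HP} in that frame. The parallel frame creates a potential which we cannot integrate in time. We therefore rotate the frame by a primitive of the low-frequency momentum density, much as in Tao's gauge transform \cite{Tao}. A better frame gives better bilinear estimates, and these in turn give a better frame. Finitely many repetitions suffice.

The third difficulty is periodicity. The waves travel around the circle about $\eps^{-2}$ times, and our estimates allow a relative change of size $\eps^2$ in each turn. Thus the problem is critical for every $s$, and the final estimate cannot lose even a logarithm. We arrange that losses occur only in terms with a spare power of $\eps$. The remaining terms are bounded by sharp bilinear estimates for the gauged variable. A gauge transform is also combined with bilinear estimates without loss in \cite{DF}, for a different system.

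\begin{remark}
The exponent $\s_0(s)$ in our proof tends to infinity as $s\downarrow\frac12$. We do not address uniqueness for data of finite energy, or the optimality of \eqref{growth}.
\end{remark}

Section~\ref{SEC:2} contains notation and local conservation laws. In Section~\ref{SEC:3} we state the main a priori bound and construct the gauge and the cuts. Section~\ref{SEC:4} is devoted to the multilinear estimates. The a priori bound and Theorem~\ref{THM} are proved in Section~\ref{SEC:5}.

\section{Preliminaries}\label{SEC:2}

\subsection{Notation}
Put $\al=2s\in(1,2)$, $D=-i\dx$, $\omega(\xi)=|\xi|^\al$ and $\Ld=\omega(D)$. Fix an even smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $[-1,1]$ and $\chi=0$ outside $(-2,2)$. Let $P_{\leq K}=\chi(D/K)$ and $P_K=P_{\leq K}-P_{\leq K/2}$. We write
\[
f^h=f(\cdot+h),\qquad \Delta_hf=f^h-f,\qquad f_I=\Pi_If=\mathbf 1_I(D)f .
\]
The family of intervals $(j\dl,(j+1)\dl]$, $j\in\Z$, is denoted by $\mathcal I_\dl$. We also fix a smooth partition $\sum_j\varphi(\xi-j)=1$ with $\operatorname{supp}\varphi\subset[-1,1]$, and put $f_{\dl,j}=\varphi(D/\dl-j)f$ and $\phi_\dl(h)=\dl\jb{\dl h}^{-2}$. A function has \emph{bandwidth} $K$ if its spectrum lies in $[-K,K]$.

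We work with a period $\ell\geq1$, and allow scalar functions on $\R$ to be \emph{twisted}: $f(x+\ell)=e^{ic}f(x)$ for some real $c$. Norms and integrals in $x$ are taken over one period, and $\iint$ means integration over $[0,T]\times[0,\ell]$. For periodic $f$, let
\[
\|f\|_\star=\sup_{x<y\leq x+\ell}\Big|\int_x^yf\,\Big|\leq\|f\|_{L^1}.
\]
If $\psi$ has supremum and total variation at most $1$, and $f$ has bandwidth $K$, summation by parts gives
\begin{equation}\label{BV}
\psi(D)f=\int_{|h|\leq\ell/2}k(h)f^h\,dh,\qquad |k(h)|\les(1+K)\jb h^{-1}.
\end{equation}

\subsection{Local conservation laws}
Recall that $\Ld f=-c_\al\,\mathrm{p.v.}\int_\R\Delta_hf\,|h|^{-1-\al}dh$, and set
\[
\E[f]=\frac{c_\al}4\int_\R|\Delta_hf|^2\frac{dh}{|h|^{1+\al}} .
\]
Averaging over an intermediate point, and the Cauchy--Schwarz inequality, give the pointwise bounds
\begin{equation}\label{E1}
|\Delta_hf|^2\les|h|^\al\big(\E[f]+\E[f]^h\big),\qquad |f-P_{\leq K}f|^2\les K^{-\al}\E[f].
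\end{equation}
If $f$ has bandwidth $1$, then by writing $f=P_{\leq1}f$ we also get
\begin{equation}\label{E2}
|\dx f|^2+|\Ld f|^2\les\E[f]\les\jb\cdot^{-1-\al}*|f|^2 .
\end{equation}

\begin{lemma}\label{LEM:cons}
Let $v$ be a smooth periodic map into $\Sp$ with $v_t=w+\ff$, where $w=v\times\Ld v$. Then
\begin{align}
\dt\E[v]+\dx\mathsf j&=\tfrac12(v\cdot\Ld\ff+\ff\cdot\Ld v)=\frac{c_\al}2\int\Delta_hv\cdot\Delta_h\ff\,\frac{dh}{|h|^{1+\al}},\label{en}\\
\det(v,v_t,v_x)&=-\dx\Sigma+\det(v,\ff,v_x).\label{mom}
\end{align}
Here $\dx\Sigma=v_x\cdot\Ld v$, and
\begin{equation}\label{stress}
\Sigma=2\E[v]-\frac{c_\al(1+\al)}2\int_0^\infty\int_0^h|\Delta_hv(x-h')|^2\,dh'\frac{dh}{h^{2+\al}}.
\end{equation}
The flux $\mathsf j$ is a dyadic sum of bilinear expressions $\mathsf j_{K_1,K_2}$ in $(P_{K_1}v,P_{K_2}w)$, whose kernels have mass $\les K_1\max(K_1,K_2)^{\al-2}$. For each $K$ there is a probability measure $\nu_1$, independent of $v$, such that
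\begin{equation}\label{jbd}
\sum_{K_1,K_2\leq K}|\mathsf j_{K_1,K_2}|\leq C_\al K^{\al-1}\nu_1*\E[v].
\end{equation}
\end{lemma}

\begin{proof}
We have $\det(v,w,v_x)=-v_x\cdot\Ld v$. Since $2v_x(x)\cdot(v(x)-v(y))=\dx|v(x)-v(y)|^2$,
\[
v_x\cdot\Ld v=2\dx\E[v]+\frac{c_\al(1+\al)}2\int_0^\infty\big(|\Delta_hv(x-h)|^2-|\Delta_hv(x)|^2\big)\frac{dh}{h^{2+\al}} .
\]
This gives \eqref{mom} and \eqref{stress}. Next, $\E[v]=\frac12v\cdot\Ld v$ and $v\cdot w=w\cdot\Ld v=v\cdot\ff=0$. So the contribution of $w$ to $2\dt\E[v]$ is $v\cdot\Ld w-w\cdot\Ld v-\Ld(v\cdot w)$. Hence \eqref{en} holds, where $\mathsf j$ is bilinear in $(v,w)$ with symbol
\[
\frac i2\,\frac{|\xi_2|^\al-|\xi_1|^\al-|\xi_1+\xi_2|^\al}{\xi_1+\xi_2}.
\]
The mean of $v$ does not contribute, and $w$ has mean zero. If $K_1\not\sim K_2$, the symbol is smooth on the dyadic box and has the stated size. If $K_1\sim K_2$, it is a combination of a smooth divided difference and $|\xi_1+\xi_2|^\al/(\xi_1+\xi_2)$. After a cutoff, the latter has an integrable kernel because $\al>1$.

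By \eqref{E1}, $|P_Kv|\les K^{-\al/2}\E[v]^{1/2}$. Let $k$ be the kernel of $P_K$. By antisymmetry,
\[
P_Kw(x)=-\frac{c_\al}2\int_{\R^2}\big(k(x-y)-k(x-y')\big)\frac{v(y)\times v(y')}{|y-y'|^{1+\al}}\,dy\,dy' .
\]
The bracket is $\les\min(1,K|y-y'|)(\phi_K(x-y)+\phi_K(x-y'))$. Thus Cauchy--Schwarz gives $|P_Kw|\les K^{\al/2}\phi_K*\E[v]^{1/2}$. Summing $K_1^{1-\al/2}K_2^{\al/2}\max(K_1,K_2)^{\al-2}$ proves \eqref{jbd}.
\end{proof}

To compare two nearby maps $n,v$ into $\Sp$, we use the classical identity
\begin{equation}\label{area}
\det(v,v_t,v_x)-\det(n,n_t,n_x)=\dt\pi_x-\dx\pi_t,\qquad \pi_\mu=\frac{\det(n,v,\partial_\mu n+\partial_\mu v)}{1+n\cdot v}.
\end{equation}
It is Stokes' formula for the geodesic homotopy from $n$ to $v$.

\subsection{An interaction inequality}
The following is a periodic form of the identities in \cite{PV,CGT}. Densities may have finitely many jumps in time. We include the jumps in the source $S$, and their $\star$-norms in $\|S\|_{L^1_t\star}$.

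\begin{lemma}\label{LEM:mor}
Let $\rho_1,\rho_2\geq0$ be periodic, with $\dt\rho_i+\dx(c_i(t)\rho_i+J_i)=S_i$. Put $m_i=\int\rho_i\,dx$ and $\mathcal J(h)=\iint(|J_1|\rho_2^h+\rho_1|J_2^h|)$. Then
\begin{align*}
\Big|\iint(c_2-c_1)\rho_1\rho_2^h\Big|\leq{}&(m_1m_2)(0)+(m_1m_2)(T)+\frac1\ell\int_0^T|c_2-c_1|m_1m_2\,dt\\
&+\mathcal J(h)+\frac1\ell\int_0^\ell\mathcal J+C\sum_{i=1,2}\|S_i\|_{L^1_t\star}\sup_tm_{3-i}.
\end{align*}
If $\rho_2$ has bandwidth $K$, then $S_1$ may be replaced by $P_{\leq K}S_1$.
\end{lemma}

\begin{proof}
Let $k$ be the periodic function equal to $\frac12-x/\ell$ on $(0,\ell)$. Then $k'$ is the periodic Dirac mass minus $1/\ell$, and $\|k*S\|_{L^\infty}\les\|S\|_\star$. Differentiate $\int_0^\ell\int_0^\ell k(y-x)\rho_1(x)\rho_2^h(y)\,dx\,dy$ in time and integrate by parts.
\end{proof}

\section{The gauge transform and the frequency cuts}\label{SEC:3}

\subsection{The rescaled problem}
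Let $N$ be dyadic, and put $\eps=N^{-(\al-1)/2}$ and $\ell=2\pi N$. Theorem~\ref{THM} will follow from this a priori bound.

\begin{proposition}\label{PROP:main}
Let $\s\geq\s_0(\al)$ be an integer and let $C_0>0$. There is $C$ such that the following holds for $0<\tau\leq1$ and $N\geq N_0(\al,\s,C_0,\tau)$. Let $u$ be a smooth $\ell$-periodic solution of $u_t=u\times\Ld u$ on $[0,T]$, where $T\leq\tau N^\al$. Suppose that
\begin{equation}\label{hyp}
\|u(t)\|_{\dot H^{\al/2}}\leq C_0\eps,\qquad \sup_{K\in2^\Z}K^\s\|P_Ku(t)\|_{L^2}\leq\be,\qquad N^{-\s}\leq\be\leq C_0\eps
\end{equation}
on $[0,T]$. Then, on the same interval,
\[
\|P_1u(t)\|_{L^2}\leq C\sup_{K\in2^\Z}K^\s\|P_Ku(0)\|_{L^2}+C\sqrt\tau\,\be .
\]
\end{proposition}

We assume \eqref{hyp} until the end of Section~\ref{SEC:4}. Fix an integer $d\geq40/(\al-1)$, so that $\eps^d\leq N^{-20}$. Fix a power of two $Q\geq10^4d$, sufficiently large in terms of $\al$. Put
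\[
\ta_0=Q^{-(d+3)(d+5)},\qquad M=N^{20/\s}.
\]
Constants in $\les$ may depend on $\al,\s,C_0$, but not on $\tau,N,\be$. We write $X\lea Y$ if $X\les M^CY$, where \emph{the exponent $C$ depends only on $\al$}. Powers of $\log N$ are $\lea1$. We take $\s_0$ so large that each of the finitely many powers $M^C$ below is at most $\eps^{-1/100}$. For large $N$ we have $T\leq N^2$ and $1+T/\ell\les\tau\eps^{-2}$.

The letter $\nu$ denotes a positive measure on $\R$ of mass $\lea1$. It may change from line to line, but it never depends on $t$ or on the cuts introduced below. A function is \emph{negligible} if it is $\lea\be N^{-10}$ in $L^\infty_tH^4_x$.

\subsection{Frames}
Let $\kappa>0$ be a small constant depending on $\al$ and $\s$, and put
\[
P=P_{\leq\kappa},\qquad\widetilde P=P_{\leq\sqrt\kappa},\qquad n=\frac{Pu}{|Pu|},\qquad \K=\det(n,n_t,n_x).
\]
By \eqref{hyp}, $\|u-Pu\|_{H^{\s-1}}\les\be$, so $n$ is well defined. Also $\E[n]+|n_x|^2+|n_t|^2$ is $O(\eps^2)$ in $L^1_x\cap L^\infty_x$.

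A frame is a matrix $R=(e_1,e_2,n)\in SO(3)$. With $e=e_1-ie_2$ and $A_\mu=\partial_\mu e_1\cdot e_2$, we have
\begin{equation}\label{frame}
\partial_\mu e=iA_\mu e-(\partial_\mu n\cdot e)n\quad(\mu=t,x),\qquad \dx A_t=\dt A_x+\K .
\end{equation}
Our frames are continuous and piecewise smooth in $t$, and they all come from the next lemma.

\begin{lemma}\label{LEM:frame}
Let $q$ be real, periodic, continuous and piecewise smooth in $t$, of bandwidth $2\sqrt\kappa$, and with $\|q\|_{L^\infty_tL^1_x}\les\eps^2$. Let $A_t$ be a periodic primitive of $\dt q+\K$ minus its mean. Then there is a frame with this $A_t$ and with
\[
A_x=q+c(t),\qquad |c(t)|\les\eps^2/N .
\]
The vector $e$ is twisted by a phase independent of $t$. If $\kappa$ is small enough, then up to errors $O(N^{-10\s})$ in each $H^k$, the function $\K$ has bandwidth $\sqrt\kappa$, and $R$ and $n_t$ have bandwidth $\ta_0/100$.
\end{lemma}

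\begin{proof}
Define $c$ by $c(0)=0$ and $\ell c'=-\int(\dt q+\K)dx$. Apply \eqref{mom} and \eqref{area} with $v=u$. They give $\int\K\,dx=-\dt\int\pi_x\,dx$, and $\|\pi_x\|_{L^1}\les\be\eps$. This proves the bound on $c$.

The second equation in \eqref{frame} now holds. It is the integrability condition for the first, so the frame exists on $[0,T]\times\R$. Its translate by $\ell$ has the same connection, and hence differs from it by a constant rotation.

Let $J=2d\s$. Expand $n=Pu\,(1+(|Pu|^2-1))^{-1/2}$ to order $J$ in $|Pu|^2-1=O(\eps)$. This shows that $n$, $n_t$ and $\K$ have bandwidth $O(J\kappa)$, up to errors $O(N\eps^J)$. The coefficients of the equation for $\dx e$ are $O(\eps)$ and have bandwidth $4\sqrt\kappa$, up to such errors. Therefore
\[
\|e_{\{|\xi|>4(j+1)\sqrt\kappa\}}\|_{L^2}\les\eps\|e_{\{|\xi|>4j\sqrt\kappa\}}\|_{L^2}+N\eps^J .
\]
Iterate this $J$ times, and take $4J\sqrt\kappa\leq\ta_0/100$. All $x$-derivatives of $e$ are bounded, so the $H^k$ bounds follow by interpolation.
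\end{proof}

The Holstein--Primakoff chart is
\[
U(\zeta)=\big(\sqrt{2-|\zeta|^2}\Re\zeta,\ -\sqrt{2-|\zeta|^2}\Im\zeta,\ 1-|\zeta|^2\big).
\]
Given a frame, we define the gauged variables $\zeta_0$ and $z$ by
\begin{equation}\label{gauge}
u=RU(\zeta_0),\qquad z=\Pi_{[-M,M]}\zeta_0 .
\end{equation}
Since $\zeta_0\sqrt{2-|\zeta_0|^2}=e\cdot(u-Pu)$, we have $\|\zeta_0\|_{H^{\s-1}}\les\be$. In particular, $\zeta_0-z$ is negligible.

We measure the quality of a frame at a dyadic resolution $\ta\in[\ta_0,Q^{-d-6}]$. Write $z_j=z_{\ta,j}$ and
\[
[Y]_j=\sup_h\iint|Y^h|\,|z_j|^2 .
\]

\begin{definition}\label{DEF}
Let $B\geq\be^2$. A \emph{$(\ta,B)$-frame} is a frame together with a splitting $A_t=A'+A''$, where $A'$ has bandwidth $2\sqrt\kappa$, such that the following holds. The function
\[
\mathsf D=\E[n]+|n_x|^2+|n_t|^2+|A_x|+|\dx A'|
\]
satisfies $\|\mathsf D+|A'|\|_{L^\infty_t(L^1\cap L^\infty)}\lea\eps^2$, and
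\begin{align}
[\,|z_l|^2]_j&\leq B\qquad\text{for }|j-l|\geq5,\label{H1}\\
[\mathsf D+|A'|]_j&\leq B\qquad\text{for }|j|\geq5,\label{H2}\\
\be^2\|A''\|_{L^1_tW^{2,\infty}_x}&\leq B.\label{H3}
\end{align}
\end{definition}

Take $q=A'=0$ and $A_t$ of mean zero. Since $T\leq N^2$, this is a $(\ta_0,N^2\be^2)$-frame. Our aim is to reduce $B$ to about $\be^2$. From now on we fix a $(\ta,B)$-frame.

\subsection{The gauged equation}\label{SS:eq}
A \emph{monomial} is an expression
\begin{equation}\label{mono}
\int Y_\iota(t,x)\prod_{i=1}^pz^{\pm}\big(t,x+h_i(\iota)\big)\,d\varrho(\iota),\qquad z^+=z,\quad z^-=\bar z,\quad 0\leq p\leq10d .
\end{equation}
The measure $\varrho$ may depend on $t$ and on the cuts, but it must be dominated by a measure of mass $\lea1$ that does not. The coefficients $Y_\iota$ have bandwidth $\ta_0$ and are, uniformly in $\iota$ and $|j|\geq5$, of one of three types:
\begin{itemize}
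\item type $0$: $Y_\iota=1$;
\item type $1$: $\|Y_\iota\|_{L^\infty_t(L^2\cap L^\infty)}\lea\eps$ and $[\,|Y_\iota|^2]_j\lea B$;
\item type $2$: $\|Y_\iota\|_{L^\infty_t(L^1\cap L^\infty)}\lea\eps^2$ and $[Y_\iota]_j\lea B$.
\end{itemize}
A product of several coefficients of nonzero type obeys the bounds of type $2$.

A finite sum of monomials is a \emph{density} if its type $0$ terms have equally many factors $z$ and $\bar z$, and its type $1$ terms have $p$ odd. It is a \emph{field} if its type $0$ terms have one more $z$ than $\bar z$, and its type $1$ terms have $p$ even. There is no condition on type $2$. By \eqref{BV}, both classes are preserved when a multiplier of bounded variation is applied to a factor or to the output.

\begin{lemma}\label{LEM:G}
Write $\G_h=R^TR^h-\mathrm{Id}$ in blocks with respect to $\R^3=\R^2\oplus\R$. For any translation-invariant lattice seminorm,
\[
\big\|\,|\G_h^{\rm off}|^2\big\|+\big\|\,|\G_h^{\rm diag}|\,\big\|\les\jb h^\al\|\mathsf D\| .
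\]
\end{lemma}

\begin{proof}
The off-diagonal blocks are bounded by $|\Delta_hn|$, and the $(3,3)$ entry is $-\frac12|\Delta_hn|^2$. For these we use \eqref{E1}. Let $d_h$ be the operator norm of the upper diagonal block. For $|h|\leq1$, \eqref{frame} gives $d_h\les\mathbf 1_{[-1,1]}*(|A_x|+|n_x|^2)$. The identity $R^TR^{2h}=(R^TR^h)(R^TR^h)^h$ gives
\[
d_{2h}\leq d_h+(d_h)^h+|\Delta_hn|\,|\Delta_hn|^h .
\]
Hence $\|d_{2h}\|\leq2\|d_h\|+C|h|^\al\|\mathsf D\|$. Since $\al>1$, iteration proves the claim.
\end{proof}

Put $L=\Ld P_{\leq M}$. Its kernel satisfies $|k(h)|\les(M^{-1}+|h|)^{-1-\al}$, and
\begin{equation}\label{comm}
R^TL(RX)=LX+\int k(h)\G_hX^h\,dh .
\end{equation}
We restrict the integral to $|h|\leq N^{30\s}$, so that $\int|k|\jb h^\al dh\lea1$. We also remove the frequency tails of the coefficients, using Lemma~\ref{LEM:frame}. Both operations cause errors $\lea N^{-10\s}$. After division by $\jb h^{\al/2}$ and $\jb h^\al$ respectively, the complex components of $\G_h^{\rm off}$ and $\G_h^{\rm diag}$ are then of types $1$ and $2$. The same discussion applies to $P$ in place of $L$. For $\dx$, it applies with $R^TR_x$ in place of $\G_h$.

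Call a vector $X$ \emph{graded} if $X_1-iX_2$ is a field and $X_3$ is a density. We will use the following rules, which are immediate from the definitions.
\begin{itemize}
\item The Taylor polynomials of degree $d$ of $U(\Pi_Iz)$ are graded. So are those of $dU(\Pi_Iz)[G]$, if $G$ is a field.
\item The operators $R^TLR$, $R^TPR$ and $R^T\dx R$ preserve graded vectors, up to the errors above.
\item Cross products of graded vectors are graded, and their inner products are densities.
\end{itemize}
The errors from Taylor expansion and from the coefficients are $\lea\be^2N^{-10}$. The errors from truncation at frequency $M$ are negligible.

Direct computation shows that $\dt U(\zeta)=U(\zeta)\times X$ is equivalent to $i\zeta_t=\partial_{\bar\zeta}U\cdot X$. Define $\Omega$ by $R^TR_t=\Omega\times{}$. Then $\Omega_3=A_t$ and $|(\Omega_1,\Omega_2)|=|n_t|$. Put
\[
\mathcal N(\zeta)=\partial_{\bar\zeta}U(\zeta)\cdot\big(R^T\Ld RU(\zeta)+\Omega\big).
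\]
For $v=RU(\zeta)$, we obtain
\begin{equation}\label{force}
i\zeta_t=\mathcal N(\zeta)+G\quad\Longleftrightarrow\quad v_t=v\times\Ld v+R\,dU(\zeta)[-iG].
\end{equation}
If $\|\zeta\|_{H^{\s-1}}\les\be$, then \eqref{comm} and Taylor expansion give, up to a negligible error,
\begin{equation}\label{Nexp}
\mathcal N(\zeta)=\Ld\zeta+F(\zeta)+g(\zeta)-A''\zeta .
\end{equation}
Here $g$ is a field with no terms of type $0$, and $F=\partial\mathcal H/\partial\bar\zeta$. The real functional $\mathcal H$ consists of the Taylor terms of degrees $4$ to $d+1$ of $\frac12\int U\cdot LU\,dx$. It is the integral of a type $0$ density, whose measures have first moment $\lea1$ because $\al>1$.

Apart from terms of bandwidth $\ta_0$, the function $(F+g)(\zeta_0)$ is $\lea\be$ in $H^{\s-1}$. Thus \eqref{force}, \eqref{Nexp} and \eqref{H3} yield the gauged equation
\begin{equation}\label{zeq}
iz_t=\Ld z+F(z)+g(z)+\rr,\qquad \be\|\rr\|_{L^1_tH^2_x}\lea B .
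\end{equation}

\subsection{Frequency cuts}\label{SS:cuts}
Define the spectral measure by $\mu_t(I)=\|z_I(t)\|_{L^2}^2$. A \emph{level} is a number $\eta\sim\eps^{-1/10}\be^2$; note that $M^C\eta\leq\eps$. For $\ld>0$, put $\psi_a(\xi)=(\xi-a)_+$. For $\ld<0$, use $\psi_a(\xi)=(a-\xi)_+$ instead. A \emph{cut} with parameter $\ld$ at time $t$ is a maximizer in
\begin{equation}\label{max}
\mathcal M_t(\ld)=\max_{a\in N^{-1}\Z}\Big(\Phi_t(a)-\frac\eta2(a-\ld)^2\Big),\qquad \Phi_t(a)=\int\psi_a\,d\mu_t .
\end{equation}
We denote the smallest maximizer by $\xi_t(\ld)$. If $\ld<\ld'$ have the same sign, then every cut for $\ld$ is at most every cut for $\ld'$. Let $-\mathsf m_t$ be the right derivative of the convex function $\Phi_t$, so that $\mathsf m_t(a)-\mathsf m_t(b)=\mu_t((a,b])$.

Comparing a cut $a$ with $a\pm1/N$, we find
\begin{equation}\label{cut1}
|\ld-a-\mathsf m_t(a)/\eta|\leq1/N,\qquad\text{and hence}\qquad|a-\ld|\les\eps^{1/10}.
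\end{equation}
Comparing it with $a\pm r$ for $r\in N^{-1}\mathbb N$, we find $\int(r-|\xi-a|)_+d\mu_t\leq\eta r^2$. Together with Bernstein's inequality, this gives
\begin{equation}\label{cut2}
\|z_I\|_{L^2}^2\leq8\eta r,\qquad\|z_I\|_{L^\infty}^2\les\eta r^2\qquad\text{if }I\subset[a-r,a+r],\ r\geq1/N .
\end{equation}

Next we measure the transversal interactions near a point $a$. Put $\jb{I,J}_h=\int|z_I|^2|z_J^h|^2dx$. Let $\mathcal P_\dl(a)$ be the set of pairs $I,J\in\mathcal I_\dl$ which lie within $Q^2\dl$ of $a$ and satisfy $\operatorname{dist}(I,J)\geq10\dl$. Define
\[
f_\dl(t,a)=\sum_{(I,J)\in\mathcal P_\dl(a)}\int\jb{I,J}_h\,d\nu(h),\qquad f(t,a)=\sum_{\substack{1/N\leq\dl\leq M\\ \dl\text{ dyadic}}}f_\dl(t,a).
\]
A \emph{window} is a set $W=\{\Theta\leq|\ld|\leq2M\}$ with $\Theta\geq Q^4\ta$. All parameters $\ld$ below lie in a window, so all cuts satisfy $|a|\geq Q^3\ta$. Let $\mathcal P_\dl(t,W)$ be the union of the sets $\mathcal P_\dl(a)$ over all cuts at time $t$ with parameter in $W$. We set
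\begin{align*}
\D(\eta,W)&=\sup_{\dl,h}\ \dl\int_0^T\sum_{(I,J)\in\mathcal P_\dl(t,W)}\jb{I,J}_h\,dt,\\
\CC(\ld)&=B+\eta\Var_{[0,T]}\xi_t(\ld)+\int_0^Tf(t,\xi_t(\ld))\,dt .
\end{align*}
We call $\CC(\ld)$ the \emph{cost} of the cut.

\section{Multilinear estimates}\label{SEC:4}

In this section $\bb(t)$ denotes a nonnegative function with $\int_0^T\bb\,dt\lea B$. It may change from line to line, but it does not depend on the cuts. We view monomials as multilinear in their factors $z^\pm$. In sums $\sum\pm\xi_i$, the signs are those of the factors.

\subsection{Interactions with the frame}
A monomial is \emph{high} if it vanishes whenever all its inputs have bandwidth $Q^2\ta$.

\begin{lemma}\label{LEM:coarse}
\textup{(i)} If $S$ is a high density with no terms of type $0$, then $\|P_{\leq Q\ta}S(t)\|_{L^1}\leq\bb(t)$.

\textup{(ii)} If $S$ is a high field, then $\iint|P_{\leq Q\ta}S|^2\lea B$.
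\end{lemma}

\begin{proof}
Split each factor along $\mathcal I_\ta$, and let $\xi_1,\dots,\xi_p$ be the centers of the intervals. There are $\lea1$ choices. We may assume that $|\xi_1|=\max|\xi_i|\geq Q^2\ta$ and $|\sum\pm\xi_i|\leq3Q\ta$. In particular $p\geq2$. By \eqref{BV}, we can apply \eqref{H1} to two pieces whose centers differ by at least $11\ta$. Likewise, \eqref{H2} applies to a piece with $|\xi_i|\geq11\ta$. Factors which are not mentioned below are bounded in $L^\infty$.

(i) For type $2$, a second center has size at least $|\xi_1|/2p$. We use the bound on $[Y]_j$ with these two factors.

For type $1$, the number $p$ is odd. Suppose first that two of $\xi_2,\dots,\xi_p$ differ by at least $11\ta$. We put their product in $L^2$, and the product of $Y$ with the first factor in $L^2$. Otherwise, $|\xi_1+2k\xi_2|\leq4Q\ta$ for an integer $k$, which must be nonzero. Then $|\xi_1|/2p\leq|\xi_2|\leq\frac23|\xi_1|$. We pair $Y$ with the second factor, and the first factor with the third.

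(ii) For types $1$ and $2$, pair $Y$ with the first factor. For type $0$, two centers differ by at least $11\ta$, since otherwise $|\sum\pm\xi_i|\geq|\xi_1|-11p\ta$. Put that pair in $L^2$.
\end{proof}

\subsection{Interactions near a cut}
We start with an elementary fact.

\begin{lemma}\label{LEM:pairs}
Let $\xi_1,\dots,\xi_p$, $p\geq4$, have diameter $r$, and suppose that $|\sum\pm\xi_i|\leq r/4$, with equally many signs of each kind. Then there are two disjoint pairs of indices such that the points of each pair differ by at least $r/4p$.
\end{lemma}

\begin{proof}
Pair the largest point with the smallest. We are done unless all other points lie within $r/4p$ of one of them, say $\xi'$. In that case, the distances from $\xi'$ to the two extreme points have sum $r$ and differ by at most $r/2$. So both are at least $r/4$. Now pair each extreme point with one of the others.
\end{proof}

We use the following Whitney decomposition. Given frequencies $(\xi_1,\dots,\xi_p)$, take the largest dyadic $\dl\geq1/N$ for which the centers of the intervals of $\mathcal I_\dl$ containing them have diameter at least $Q\dl$. That diameter is then less than $2Q\dl$. This partitions the tuples into \emph{boxes of scale $\dl$} and a remainder of diameter $O(1/N)$. The part of the remainder within $O(1/N)$ of a fixed point contributes $\lea\be^4/N$ in $L^1_x$ to a monomial with $p\geq4$. Since $T\be^4/N\les\be^2\leq B$, we always absorb it into $\bb$.

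A type $0$ monomial is \emph{anchored} at a set $\mathcal A$ if its symbol vanishes unless some $\xi_i$ lies within $d\cdot\operatorname{diam}\{\xi_i\}$ of $\mathcal A$. The basic example is
\begin{equation}\label{anch}
\Pi_IF(z)-F(\Pi_Iz),\qquad\text{which is anchored at }\partial I .
\end{equation}
Indeed, if all inputs are farther than this from $\partial I$, then the inputs and the output all lie in $I$ or all lie outside $I$. Multiplying by further factors preserves the property.

\begin{lemma}\label{LEM:fine}
Let $S$ be a type $0$ density with $p\geq4$, anchored at a set $\mathcal A$ of two cuts. For $1/N\leq\dl\leq\ta$, we have $P_{\leq Q\dl}S=S'+\dx S''$, where
\begin{equation}\label{split}
\|S'\|_{L^1}\leq\bb(t)+\sum_{a\in\mathcal A}f(t,a),\qquad|S''|\leq\eta\dl\sum_{a\in\mathcal A}\nu*\big|z_{[a-Q^2\dl,a+Q^2\dl]}\big|^2 .
\end{equation}
\end{lemma}

\begin{proof}
At each scale $\dl'$, only $O(1)$ boxes contribute, and their intervals lie within $5dQ\dl'$ of a cut $a$. Let $\xi_i$ be the centers. If $|\sum\pm\xi_i|\leq Q\dl'/4$, then Lemma~\ref{LEM:pairs} gives two disjoint pairs in $\mathcal P_{\dl'}(a)$. The $L^1$ norm of this term is thus at most $f_{\dl'}(t,a)$.

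Otherwise, the term has spectrum in $|\xi|\geq Q\dl'/5$, and it survives $P_{\leq Q\dl}$ only if $\dl'\leq10\dl$. Taking a primitive costs a factor $O(1/\dl')$. By \eqref{cut2}, two factors contribute $O(\eta\dl'^2)$ in $L^\infty$. We bound two others by \eqref{BV}, and sum over $\dl'\leq10\dl$.
\end{proof}

The next lemma estimates the effect of a jump of a cut.

\begin{lemma}\label{LEM:jump}
Let $a<b$ be cuts of the same sign at the same time. Let $S$ be a density in which each monomial has one factor projected to $J=(a,b]$. Then $\|P_{\leq Q\ta}S\|_\star\lea\eta|J|$. For type $0$, the projection $P_{\leq Q\ta}$ is not needed.
\end{lemma}

\begin{proof}
The terms with $p=1$ are removed by the projection. Suppose next that $p\geq2$, and that the term is not a quadratic one of type $0$. Then $\|z_J\|_{L^\infty}\les\sqrt\eta\,|J|$, and the product of the other factors is $\lea\eps^2\be\les\sqrt\eta$ in $L^1$.

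For a quadratic term of type $0$, split the other factor according to the distance $r$ of its frequency from $a$. By \eqref{cut2}, the part with $r\leq4|J|$ contributes $O(\eta|J|)$ in $L^1$. For each larger dyadic $r$, the product has frequency $\sim r$ and is $O(\eta|J|r)$ in $L^\infty$. Its $\star$-norm is therefore $O(\eta|J|)$. There are $O(\log N)$ such $r$.
\end{proof}

For a fixed real multiplier $\psi$, equation \eqref{zeq} gives the flux
\begin{equation}\label{flux}
\Fl(\psi):=\frac d{dt}\int\psi\,d\mu_t=2\Im\int\overline{\psi(D)z}\,\big(F(z)+g(z)+\rr\big)dx .
\end{equation}
The contribution of $F$ is obtained from $\mathcal H(z)$ by multiplying its symbols by $i\sum\pm\psi(\xi_i)$, on the set $\sum\pm\xi_i=0$. This factor is unchanged when an affine function is added to $\psi$. That is how the conservation of mass and momentum enters.

\begin{lemma}\label{LEM:cost}
For almost every $\ld\in W$, the function $t\mapsto\xi_t(\ld)$ is piecewise constant, and at each jump both one-sided values are cuts. Moreover,
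\[
\int_W\CC(\ld)\,d\ld\lea\D(\eta,W)+B .
\]
\end{lemma}

\begin{proof}
We treat $\ld>0$; the other sign is the same. By \eqref{cut1}, the parameters whose cuts lie in a given interval of length $r$ form a set of measure at most $r+2/N$. Hence $\int_W\int_0^Tf\,dt\,d\ld\lea\D$.

Only finitely many lattice points can be cuts. Two of them, $a<b$, tie in \eqref{max} exactly when
\[
\ld=\ld_{ab}(t):=\frac{a+b}2+\frac{\Phi_t(a)-\Phi_t(b)}{\eta(b-a)} .
\]
These functions are Lipschitz. So for almost every $\ld$ there are finitely many ties, and the first assertion follows by continuity.

By monotonicity, the maximizers for a given $\ld$ are consecutive in the set of all cuts at time $t$. A jump is at most the sum of the gaps between them. The area formula for $\ld_{ab}$ therefore gives
\begin{equation}\label{var}
\eta\int_{W\cap(0,\infty)}\Var\xi_t(\ld)\,d\ld\leq\int_0^T\sum_{a<b}|\Fl(\psi_a-\psi_b)|\,dt,
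\end{equation}
where the sum runs over consecutive cuts at time $t$.

Put $\psi=\psi_a-\psi_b$. It vanishes on $|\xi|\leq Q^2\ta$ and has variation $b-a$. By Lemma~\ref{LEM:coarse}, the terms $g$ and $\rr$ contribute at most $(b-a)\bb$ to $\Fl(\psi)$. For $F$, a box of scale $\dl$ contributes only if its convex hull contains $a$ or $b$. After subtracting a constant, the supremum and the variation of $\psi$ on that hull are $\les\min(\dl,b-a)$. So \eqref{BV} and Lemma~\ref{LEM:pairs} give
\begin{equation}\label{fluxab}
|\Fl(\psi_a-\psi_b)|\leq(b-a)\bb(t)+\sum_\dl\min(\dl,b-a)\big(f_\dl(t,a)+f_\dl(t,b)\big).
\end{equation}
The gaps $(a,b)$ are disjoint. Hence $\sum(b-a)\lea1$. Also $\sum\min(\dl,b-a)\les\dl$, when the sum is taken over gaps with an endpoint within $Q^2\dl$ of a fixed interval of $\mathcal I_\dl$. Thus \eqref{var} is $\lea\D+B$.
\end{proof}

\subsection{High-frequency bilinear estimates}
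Fix $Q/N\leq\dl\leq\ta$, and put
\[
I_\ld=\big(\xi_t(\ld),\xi_t(\ld+10\dl)\big],\qquad\rho_\ld=\chi\Big(\frac{|I_\ld|}{20\dl}\Big)|z_{I_\ld}|^2,\qquad m_\ld=\int\rho_\ld\,dx .
\]
A given frequency lies in $I_\ld$ for a set of $\ld$ of measure $O(\dl)$. This and \eqref{cut2} give
\begin{equation}\label{mass}
m_\ld\les\eta\dl,\qquad m_\ld\les\be^2\jb\ld^{2-2\s},\qquad\int m_\ld\,d\ld\les\dl\be^2 .
\end{equation}

\begin{lemma}\label{LEM:law}
For almost every $\ld$, we have
\[
\dt\rho_\ld+\dx\big(\omega'(\xi_t(\ld))\rho_\ld+J'+J''\big)=S,\qquad\|S\|_{L^1_t\star}\lea\CC(\ld)+\CC(\ld+10\dl).
\]
Here $J''$ obeys the bound for $S''$ in \eqref{split} with $\mathcal A=\partial I_\ld$, and it vanishes if $|I_\ld|\geq40\dl$. Also,
\begin{equation}\label{J1}
|J'|\leq C_\al\dl|\ld|^{\al-2}\nu_1*\rho_\ld
\end{equation}
for a probability measure $\nu_1$ independent of $t$ and $\ld$.
\end{lemma}

\begin{proof}
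Between jumps, we may assume that $|I_\ld|\leq40\dl$. Put $w=z_{I_\ld}$ and $a=\xi_t(\ld)$. Then
\[
\dt|w|^2=2\Im\bar w\big(\Ld w+F(w)\big)+2\Im\bar w\big(\Pi_{I_\ld}F(z)-F(w)+\Pi_{I_\ld}(g+\rr)\big).
\]
The last term has bandwidth $Q\dl$. It is handled by \eqref{anch} and Lemmas~\ref{LEM:coarse} and~\ref{LEM:fine}.

The linear term gives a flux with symbol $(\omega(\xi)-\omega(\xi'))/(\xi-\xi')$. Subtract $\omega'(a)$ and cut off smoothly at distance $O(\dl)$ from $a$. The remaining kernel is bounded by $C_\al\dl|\ld|^{\al-2}\phi_\dl\otimes\phi_\dl$.

Since $F=\partial\mathcal H/\partial\bar w$, the term $\Im\bar wF(w)$ is a superposition of differences of two translates of the same product. The measures have first moment $\lea1$. So this term is the derivative of a flux bounded by $\|w\|_{L^\infty}^2\,\nu*|w|^2\les\eta\dl^2\nu*|w|^2$. As $M^C\eta\leq\eps$, this proves \eqref{J1}.

Suppose that the endpoints jump by a total amount $r$. By Lemma~\ref{LEM:jump}, $|w|^2$ changes by $\lea\eta r$ in the $\star$-norm. The cutoff changes by $O(r/\dl)$, and the mass is $O(\eta\dl)$ on any side of the jump where the cutoff is nonzero. So the jumps contribute at most the cost.
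\end{proof}

\begin{lemma}\label{LEM:HH}
Let $r\geq Q^3\dl$. Let $\mathcal L$ be a set such that $\ld$, $\ld+10\dl$, $\ld+r$ and $\ld+r+10\dl$ lie in $W$ for all $\ld\in\mathcal L$. Then
\[
\sup_h\int_{\mathcal L}\frac\dl{\jb\ld}\iint\rho_\ld\rho_{\ld+r}^h\,d\ld\les\frac\tau{\eps^2}\sup_t\int_{\mathcal L}\jb{|\ld|+r}\,m_\ld m_{\ld+r}\,d\ld+M^C\eta\dl\big(\D(\eta,W)+B\big).
\]
\end{lemma}

\begin{proof}
Let $a=\xi_t(\ld)$ and $b=\xi_t(\ld+r)$. By \eqref{cut1}, $b-a\geq r/2$. Since $\omega'$ is increasing and $|\ld|,|\ld+r|\geq Q^4\dl$, the relative velocity satisfies
\[
c:=\omega'(b)-\omega'(a)\geq C_\al^{-1}Q^3\dl\max\big(|\ld|^{\al-2},|\ld+r|^{\al-2}\big),\qquad c\les\jb{|\ld|+r}.
\]
Let $X=\sup_h\int_{\mathcal L}\iint c\,\rho_\ld\rho_{\ld+r}^h\,d\ld$, which is finite. Apply Lemma~\ref{LEM:mor} and integrate over $\mathcal L$. The terms involving $m_1m_2$ give the first term of the claim. By \eqref{J1}, the fluxes $J'$ contribute at most $C_\al Q^{-3}X\leq X/2$. The sources contribute $\lea\eta\dl(\D+B)$, by \eqref{mass} and Lemma~\ref{LEM:cost}.

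It remains to treat $J''$. Consider a $Q^2\dl$-neighborhood of an endpoint $a'$ of one of the two intervals, together with the other interval. They are covered by $O(1)$ pairs in $\mathcal P_{\dl'}(a')$, with $\dl'$ a dyadic number close to $(b-a)/100$. The corresponding term is therefore at most $\eta\dl f(t,a')$, with $\nu$ translated by $\pm h$. Lemma~\ref{LEM:cost} applies uniformly in $h$, and bounds its integral by $M^C\eta\dl(\D+B)$.
\end{proof}

We can now close the estimates for the cuts, by comparing several levels.

\begin{proposition}\label{PROP:cuts}
Let $\eta=\eps^{-1/10}\be^2$, $\Theta=Q^{d+4}\ta$ and $W=\{\Theta\leq|\ld|\leq2M\}$. Then
\[
\D(\eta,W)+\int_W\CC(\ld)\,d\ld\lea B .
\]
\end{proposition}

\begin{proof}
For $0\leq k\leq d$, put $\eta_k=Q^{6(d-k)}\eta$, $W_k=\{Q^{k+4}\ta\leq|\ld|\leq2M\}$ and $\D_k=\D(\eta_k,W_k)$. Trivially $\D_0\lea N^2\be^4$. We claim that
\begin{equation}\label{rec}
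\D_{k+1}\lea B+\eta\D_k .
\end{equation}
Iterating this $d$ times gives $\D_d\lea B$, and Lemma~\ref{LEM:cost} then completes the proof.

Consider the pairs of scale $\dl'$ in $\D_{k+1}$. If $\dl'\geq\ta$, we use \eqref{H1}. If $\dl'\leq Q^4/N$, Bernstein's inequality bounds their contribution by $CT\dl'^2\be^4\les B$. In the remaining range, subdivide the intervals into intervals of length $\dl=\dl'/Q^3$. The resulting pairs have the form $(I,I+r)$, with $O(1)$ possible values $r\geq Q^3\dl$. Fix $r$.

Such a pair lies within $Q^5\dl$ of a cut $a$ of level $\eta_{k+1}$. Put $\ld_*=a+\mathsf m_t(a)/\eta_k$, and let $b$ be a cut of level $\eta_k$ with parameter $\ld_*+y$. Use \eqref{cut1} for $b$ and \eqref{cut2} for $a$. They give
\[
|b-a-y|\leq8Q^{-6}|b-a|+1/N .
\]
Hence $|b-a-y|\leq\dl$ whenever $|y|\leq2Q^5\dl$. Write $I=(c,c+\dl]$. For every $\ld\in\ld_*-a+[c-5\dl,c-4\dl]$, the intervals $I_\ld$ and $I_{\ld+r}$ of level $\eta_k$ then contain $I$ and $I+r$, and have length at most $13\dl$. All these parameters lie in $W_k$, unless the pair misses $[-M,M]$.

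Each $\ld$ is used by $O(1)$ intervals $I$. Also $|z_I|^2\leq\nu*\rho_\ld$ by \eqref{BV}, and likewise for $I+r$. Let $\mathcal L$ be the largest set allowed in Lemma~\ref{LEM:HH}. By that lemma and \eqref{mass},
\[
\dl\int_0^T\sum_I\jb{I,I+r}_h\,dt\lea\sup_{h'}\int_{\mathcal L}\iint\rho_\ld\rho_{\ld+r}^{h'}\,d\ld\lea\eps^{-2}\be^4+\eta(\D_k+B).
\]
This proves \eqref{rec}.
\end{proof}

From now on, $\eta$, $\Theta$ and $W$ are those of Proposition~\ref{PROP:cuts}. If $\dl\geq\eps^{1/15}$, then $|\xi_t(\ld)-\ld|\leq\dl$ by \eqref{cut1}. In this range we therefore have, with no loss,
\begin{equation}\label{smooth}
|z_{\dl,j}|^2\les\phi_\dl*\rho_\ld\qquad\text{for }\ld\in[(j-5)\dl,(j-4)\dl].
\end{equation}

\subsection{The low-frequency part and the change of gauge}
Put
\[
B_j=\tau\be^2\jb j^{-\s}+\eps B .
\]
It is important that the estimates \eqref{sharp} below have no power of $M$.

\begin{proposition}\label{PROP:step}
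Suppose that there is a $(\ta,B)$-frame, and that $\ta'=Q^{d+5}\ta\leq Q^{-d-6}$. Then there is a $(\ta',B')$-frame with $B'\lea\be^2+\eps B$. In the new frame, at resolution $\ta'$, we have
\begin{equation}\label{sharp}
\begin{gathered}
{}[\,|z_l|^2]_j\les B_j\quad(|j-l|\geq5),\qquad[\mathsf D]_j\les B_j\quad(|j|\geq5),\\
\be^2\|A''\|_{L^1_tW^{2,\infty}_x}\les\eps B .
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Until the last paragraph, $z$ and $[\cdot]_j$ refer to the old frame and the old resolution. Note that $\ta'=Q\Theta$. Lemma~\ref{LEM:HH} with $\dl=\ta$, together with \eqref{mass}, \eqref{smooth} and Proposition~\ref{PROP:cuts}, gives
\begin{equation}\label{HHsharp}
[\,|z_l|^2]_j\les B_j\qquad\text{if }|j\ta|,|l\ta|\geq2\Theta\text{ and }|j-l|\geq Q^3 .
\end{equation}

\smallskip\noindent
\textbf{Step 1: The low-frequency map.}
By Proposition~\ref{PROP:cuts}, we can choose $\ld_\pm\in\pm[3\Theta,4\Theta]$ with $\CC(\ld_\pm)\lea B$. Let $\Pi$ be the projection to $(\xi_t(\ld_-),\xi_t(\ld_+)]$, and put
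\[
z^\flat=\Pi z,\qquad v=RU(z^\flat).
\]
Then $\int\E[v]\,dx\les\eps^2$. Up to errors $\lea\be^2N^{-10}$, the map $v$ has bandwidth $6d\Theta$. Between jumps, \eqref{force}, \eqref{Nexp} and \eqref{zeq} give $v_t=v\times\Ld v+\ff$, where
\[
\ff=R\,dU(z^\flat)[-i(G+\rr')],\qquad G=\Pi(F+g)(z)-(F+g)(\Pi z),\qquad\be\|\rr'\|_{L^1_tH^2_x}\lea B .
\]
The field $G$ is high, and its type $0$ part is anchored at the two cuts. Consider the two sources
\[
S_1=\tfrac12(v\cdot\Ld\ff+\ff\cdot\Ld v),\qquad S_2=\det(v,\ff,v_x)+\dx\frac{\det(n,v,\ff)}{1+n\cdot v}.
\]
The contribution of $\rr'$ to each is $\les\eps\|\rr'\|_{H^2}$ in $L^1_x$; for $S_1$, use the last expression in \eqref{en}. By the rules of Section~\ref{SS:eq}, the contribution of $G$ is a high density with anchored type $0$ part, up to a negligible error. Lemmas~\ref{LEM:coarse} and~\ref{LEM:fine}, and \eqref{H1}, now give
\begin{equation}\label{lowS}
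P_{\leq Q\ta}S_i=S_i'+\dx S_i'',\qquad\iint|S_i'|\lea\frac\eps\be B,\qquad[S_i'']_j\lea\eta B\quad(|j\ta|\geq\ta'/2).
\end{equation}

Let $\pi$ be the form in \eqref{area}. Both $\E[v]$ and $\pi_x$ are densities in $z^\flat$, up to errors smaller than $\eta/N$ in $L^1$. Each jump of a cut has size at least $1/N$. So by Lemma~\ref{LEM:jump}, the jumps of $P_{\leq Q\ta}\E[v]$ and of $\widetilde P\pi_x$ have total $\star$-norm $\lea B$.

\smallskip\noindent
\textbf{Step 2: Interaction with the energy density.}
We claim that
\begin{equation}\label{LH}
[\E[v]]_j\les B_j\qquad\text{for }|j\ta|\geq\ta' .
\end{equation}
We may assume $|j\ta|\leq M+1$. Take $\dl=\ta$, and choose $\ld$ as in \eqref{smooth} with $\CC(\ld)+\CC(\ld+10\ta)\lea B$. We apply Lemma~\ref{LEM:mor} to $\rho_1=\E[v]$, with $c_1=0$, and to $\rho_2=\rho_\ld$. The velocity $c_2$ has a fixed sign, and $|c_2|\geq(|\ld|/2)^{\al-1}$. Put $X=\sup_h\iint\E[v]\rho_\ld^h$.

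Use \eqref{jbd} with $K=50d\Theta$. The remaining part of $\mathsf j$ is $\lea\be N^{-10}$ in $L^\infty$. So the fluxes $\mathsf j$ and $J'$ contribute at most
\[
C_\al\big((d\Theta)^{\al-1}+\ta|\ld|^{\al-2}\big)X+\eps B .
\]
Since $|\ld|\geq Q\Theta/2$ and $Q$ is large, the term with $X$ is absorbed.

We treat $S_1''$ as a flux. It contributes $\lea\eta B$ by \eqref{lowS}. By \eqref{E2}, $\E[v]\les\E[n]+\nu*|z^\flat|^2$ up to a harmless error. So $J''$ also contributes $\lea\eta B$, by \eqref{H1} and \eqref{H2}. The sources and jumps contribute $\lea\eps\be B+\eps^2B$. Finally, the terms involving $m_1m_2$ are $\les\jb\ld(1+T/\ell)\eps^2\sup_tm_\ld\les\tau\be^2\jb j^{-\s}$. Hence $X\les B_j$, and \eqref{LH} follows from \eqref{smooth}.

\smallskip\noindent
\textbf{Step 3: The other low-frequency quantities.}
Consider
\[
\mathcal R_1=e\cdot P(u-v),\qquad\mathcal R_2=e\cdot P(u\times\Ld u-v\times\Ld v).
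\]
Up to negligible errors, these are high fields of bandwidth $\ta$. By Lemma~\ref{LEM:coarse}(ii), $[\,|\mathcal R_i|^2]_j\lea\be^2B$. Since $e\cdot Pu=0$ and $e\cdot n_t=|Pu|^{-1}e\cdot Pu_t$, we have
\[
|z^\flat|\les|v-Pv|+|\mathcal R_1|,\qquad|n_t|\les|P(v\times\Ld v)|+|\mathcal R_2| .
\]
Also $\E[n]\les\E[v]+\E[v-n]$ and $|v-n|\les|z^\flat|$. Therefore \eqref{E1}, \eqref{E2} and \eqref{LH} give
\begin{equation}\label{LH2}
\big[\,|z^\flat|^2+|v_x|^2+|\Ld v|^2+\E[n]+|n_x|^2+|n_t|^2\big]_j\les B_j\qquad\text{for }|j\ta|\geq\ta' .
\end{equation}

\smallskip\noindent
\textbf{Step 4: The new frame.}
Let $\pi_t'$ be obtained from $\pi_t$ by replacing $v_t$ with $v\times\Ld v$. By \eqref{mom} and \eqref{area}, between jumps,
\[
\dt\pi_x+\K=\dx(\pi_t'-\Sigma)+S_2 .
\]
Let $q$ be $\widetilde P\pi_x$, with each of its finitely many jumps spread linearly over a very short time interval. Then $\|q\|_{L^\infty_tL^1_x}\les\eps^2$, and $[q-\widetilde P\pi_x]_j$ is as small as we wish. Set
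\[
A'=\widetilde P(\pi_t'-\Sigma+S_2'').
\]
The function $\dt q+\K-\dx A'$ is the sum of $\widetilde PS_2'$, the error $(1-\widetilde P)\K$, and the spread jumps. Subtract its mean, and let $A''$ be the primitive of mean zero. By Step 1,
\[
\be^2\|A''\|_{L^1_tW^{2,\infty}_x}\lea\eps\be B .
\]
Lemma~\ref{LEM:frame} gives a frame with $A_t=A'+A''$ and $A_x=q+c(t)$.

Let $|j\ta|\geq\ta'$. We have $[c]_j\les(T/N)\eps^2\be^2\jb j^{-\s}\les B_j$. Moreover,
\[
|\pi_x|+|\pi_t'|\les|z^\flat|\big(|n_x|+|v_x|+|n_t|+|\Ld v|\big),\qquad|\dx\Sigma|\leq|v_x||\Ld v| .
\]
So \eqref{lowS} and \eqref{LH2} give $[\mathsf D]_j\les B_j$ for the new function $\mathsf D$. In \eqref{stress}, use \eqref{E1} for $H^{-1}\leq h\leq H$, where $H$ is a large fixed power of $N$, and estimate the two tails trivially. This gives $[A']_j\lea B_j$. The same formulas give the bounds in $L^1\cap L^\infty$ required by Definition~\ref{DEF}.

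Finally, up to a negligible error, the new gauged variable is $z$ times a bounded function of bandwidth $\ta_0$. Its piece of index $j'$ at resolution $\ta'$ is thus bounded by $C\sum\phi_{\ta'}*|z_j|$, summed over $|j\ta-j'\ta'|\leq1.1\,\ta'$. This transfers the bounds for $\mathsf D$ and $A'$. If $|j'-l'|\geq5$, the corresponding old indices satisfy $|j-l|\ta\geq2\ta'$. We may assume $|j|\geq|l|$, since $[\,|z_l|^2]_j$ is symmetric in $j$ and $l$. Then $|j\ta|\geq\ta'$. If $|l\ta|\geq2\Theta$, we use \eqref{HHsharp}. Otherwise $z_l=(z^\flat)_{\ta,l}$, and we use \eqref{LH2}. This proves \eqref{sharp} and the proposition.
\end{proof}

\section{Well-posedness}\label{SEC:5}

\subsection{Local well-posedness}

\begin{proposition}\label{PROP:LWP}
Each $u_0\in C^\infty(\T;\Sp)$ generates a unique maximal smooth solution of \eqref{LL}, which continues as long as its $H^3$ norm stays bounded. For solutions bounded in $H^3$, we have
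\[
\|u(t)\|_{H^k}\leq e^{C_k|t|}\|u(0)\|_{H^k},\qquad\|u(t)-u'(t)\|_{L^2}\leq e^{C|t|}\|u(0)-u'(0)\|_{L^2}.
\]
\end{proposition}

\begin{proof}
Constants in this proof depend on the $H^3$ norms. Let $\mathcal T=\Ld\dx^{-1}$, with symbol $0$ at the origin. It has order $\al-1<1$. We first show that, for $|u|=1$ and any vector-valued $v$,
\begin{equation}\label{key}
\Big|\int v\cdot(u\times\Ld v)\Big|+\Big|\int\det(v,u_x,\mathcal Tv)\Big|\les\|v\|_{L^2}\big(\|v\|_{L^2}+\|u\cdot v\|_{H^1}\big).
\end{equation}
The function $\omega'$ is H\"older continuous of order $\al-1$. Hence, by Fourier series, the operators $[\Ld,u]-\al u_x\mathcal T$ and $[\mathcal T,u]$ are bounded on $L^2$. The first integral in \eqref{key} equals $\frac12\int v\cdot[u\times{},\Ld]v$, so it reduces to the second. Since $u\cdot u_x=0$,
\[
\det(v,u_x,\mathcal Tv)=(u\cdot v)\det(u,u_x,\mathcal Tv)+(u\cdot\mathcal Tv)\det(v,u_x,u).
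\]
For the first term, use the duality of $H^1$ and $H^{-1}$. For the second, commute $\mathcal T$ with $u$. This proves \eqref{key}.

For $v=\dx^ku$, the equation gives $v_t=u\times\Ld v+k\,u_x\times\mathcal Tv+\mathcal R$. Moser's product estimate gives $\|\mathcal R\|_{L^2}\les\|u\|_{H^k}$. Differentiating $|u|^2=1$ gives $\|u\cdot v\|_{H^1}\les\|u\|_{H^k}$. So \eqref{key} proves the $H^k$ bound.

For $v=u'-u$, we have $v_t=u\times\Ld v+v\times\Ld u'$ and $u\cdot v=-\frac12|v|^2$. Thus $\|u\cdot v\|_{H^1}\les\|v\|_{L^2}$, and \eqref{key} proves the difference bound.

For existence, add the term $\mu(u_{xx}+|u_x|^2u)$ with $0<\mu\leq1$. Since $\al<2$, the resulting equation is semilinear parabolic. It preserves $|u|=1$, because $|u|^2-1$ solves a linear homogeneous heat equation. After an integration by parts, the new term contributes at most $C\mu\|u\|_{H^k}^2$ to the energy estimate. The bounds are therefore uniform in $\mu$, for a time depending only on $\|u_0\|_{H^3}$. Let $\mu\to0$ and use compactness.
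\end{proof}

\subsection{The a priori bound}

\begin{proof}[Proof of Proposition~\ref{PROP:main}]
Start from the $(\ta_0,N^2\be^2)$-frame. After $d$ applications of Proposition~\ref{PROP:step}, we have $B\lea\be^2$. One more application gives a $(\ta,B)$-frame with $\ta=Q^{-2(d+5)}$ and $B\lea\be^2$, for which
\begin{equation}\label{sharp2}
[\,|z_l|^2]_j,\ [\mathsf D]_j\les\be^2\big(\tau\jb j^{-\s}+\eps^{1/2}\big),\qquad\|A''\|_{L^1_tL^\infty_x}\les\eps^{1/2},
\end{equation}
in the ranges of \eqref{sharp}. We work in this frame, with the cuts of Proposition~\ref{PROP:cuts}. Let $\Gamma\geq0$ be smooth, supported in $[\frac18,8]$, and equal to $1$ on $[\frac14,4]$. We will prove
\begin{equation}\label{goal}
\Big|\int\Gamma\,d\mu_t-\int\Gamma\,d\mu_0\Big|\les\tau\be^2+o(\be^2)\qquad(N\to\infty).
\end{equation}

\smallskip\noindent
\textbf{Step 1: Removing the self-interactions.}
Fix a dyadic $\dl_1\sim\eps^{1/20}$, and put $\chi_r=\prod_{i<i'}\chi((\xi_i-\xi_{i'})/r)$. This is the Fourier transform of a measure of mass $O(1)$. Let $\Fl^<$ be the contribution of $F$ to \eqref{flux}, with its symbols multiplied by $\chi_{\dl_1}$. Let $\Fl^>=\Fl-\Fl^<$.

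Take $\ld\in[\frac18,8]$ and $a=\xi_t(\ld)$, so that $|a-\ld|\ll\dl_1$. The proof of \eqref{fluxab} gives
\[
|\Fl^<(\psi_a)|+|\Fl^>(\psi_a-\psi_\ld)|\leq\dl_1\big(f(t,a)+\bb(t)\big).
\]
Indeed, in the first term only boxes of scale $O(\dl_1)$ near $a$ occur, and $\psi_a$ varies by $O(\dl_1)$ on them. In the second, the multiplier has variation at most $\dl_1$. Its boxes have diameter at least $\dl_1$, so they again give pairs in $\mathcal P_\dl(a)$.

By \eqref{max}, $\dt\mathcal M_t(\ld)=\Fl(\psi_{\xi_t(\ld)})$ almost everywhere. By \eqref{cut1}, $\mathcal M_t(\ld)=\Phi_t(\ld)+O(\eps^{1/10}\be^2)$. Integrate in time, and against $\Gamma''(\ld)\,d\ld$. Since $\int\Gamma''(\ld)\psi_\ld\,d\ld=\Gamma$, Proposition~\ref{PROP:cuts} yields
\begin{equation}\label{reduced}
\int\Gamma\,d\mu_t-\int\Gamma\,d\mu_0=\int_0^t\Fl^>(\Gamma)\,dt'+O(M^C\eps^{1/20}\be^2).
\end{equation}
The error is $o(\be^2)$, and no sharp cutoff remains. The term $\rr$ is $-\Pi_{[-M,M]}(A''\zeta_0)$ plus a negligible function. So it also contributes $o(\be^2)$, by \eqref{sharp2}.

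\smallskip\noindent
\textbf{Step 2: Nearby frequencies.}
Consider the contribution of $F$ with the cutoff $\chi_{2r}-\chi_r$, for dyadic $\dl_1\leq r\leq Q^4\ta$. The frequencies have diameter between $r$ and $4r$. One of them lies in the support of $\Gamma$, so all lie in $[\frac1{10},9]$.

Split the factors into the smooth pieces $z_{\dl,j}$, with $\dl=r/Q^4$. By Lemma~\ref{LEM:pairs}, each contributing tuple has two disjoint pairs $(j,j+k)$ with $Q^3\leq k\leq5Q^4$. Lemma~\ref{LEM:HH} with $\mathcal L=[\frac1{20},10]$, together with \eqref{mass} and \eqref{smooth}, gives
\[
\sup_h\ \dl\sum_j\iint|z_{\dl,j}|^2|z_{\dl,j+k}^h|^2\les\tau\eps^{-2}\be^4+M^C\eta B\les(\tau+\eps)\be^2,
\]
where we sum over the relevant $j$.

On each tuple, subtract from $\Gamma$ its tangent line at the center of the first piece. After a smooth cutoff, what remains has kernel bounded by $C\dl^2\phi_\dl$, uniformly in the tuple. In the quartic part of $\mathcal H$, we may replace $L$ by $\Ld P_{\leq100}$, whose kernel has mass $O(1)$. The higher parts have an extra factor $M^C\be^2\leq1$. The time integral of this contribution is therefore $O(\dl(\tau+\eps)\be^2)$. It can be summed over $r$ with no loss.

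\smallskip\noindent
\textbf{Step 3: Separated frequencies and the frame.}
It remains to treat $g$, and the part of $F$ in which the frequencies have diameter at least $Q^4\ta$. Split the factors into the pieces $z_j$, and pair them as in Lemmas~\ref{LEM:coarse} and~\ref{LEM:pairs}. A monomial with an unused factor contributes $\lea\be B=o(\be^2)$. This leaves three cases.

The first two are type $0$ with $p=4$, and type $1$ with $p=3$. Let $j$ be the index of largest modulus. We may replace $L$ by $LP_{\leq C\jb j}$, whose kernel satisfies $\int|k|\jb h^{\al/2}dh\les\jb j^2$. The piece $z_j$ belongs to one of the two pairs. So Lemma~\ref{LEM:G} and \eqref{sharp2} bound the total by
\[
C\be^2\sum_{|j|\les M}\jb j^5\big(\tau\jb j^{-\s}+\eps^{1/2}\big)^{1/2}\big(\tau+\eps^{1/2}\big)^{1/2}\les\tau\be^2+o(\be^2).
\]

The last case is type $2$ with $p=2$. Both frequencies then have modulus in $[\frac1{10},9]$. There are three such terms in $g$.
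\begin{itemize}
\item The first comes from the upper diagonal block in \eqref{comm}. There $L$ acts at frequencies of size $\sim1$, so we may replace its kernel by a fixed Schwartz function and use Lemma~\ref{LEM:G}.
\item The second comes from the $(3,3)$ entry. Up to a negligible error, it equals $-(n\cdot\Ld n)z=-2\E[n]z$.
\item The third is $-A'z$. Its contribution has the symbol $\Gamma(\xi)-\Gamma(\xi')$, which is a smooth multiple of $\xi-\xi'$. So we can move a derivative onto $A'$.
\end{itemize}
Each of them contributes at most a sum of $O(1)$ quantities $C[\mathsf D]_j$, plus a negligible error. By \eqref{sharp2}, this completes the proof of \eqref{goal}.

The same argument, with negative parameters $\ld$, proves \eqref{goal} for $\Gamma(-\xi)$. By \eqref{gauge},
\[
u=n+\sqrt2\,(e_1\Re z-e_2\Im z)+o(\be)\qquad\text{in }L^2 .
\]
By the bandwidth of $R$, this gives
\[
\|P_1u(t)\|_{L^2}^2\les\int\big(\Gamma(\xi)+\Gamma(-\xi)\big)d\mu_t+o(\be^2)\les\|z(0)\|_{L^2}^2+\tau\be^2+o(\be^2).
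\]
Finally, $\|z(0)\|_{L^2}\les\|u(0)-Pu(0)\|_{L^2}\les\sup_KK^\s\|P_Ku(0)\|_{L^2}$. For $N\geq N_0$, the term $o(\be^2)$ is at most $\tau\be^2$.
\end{proof}

\subsection{Global well-posedness}

\begin{proof}[Proof of Theorem~\ref{THM}]
Fix an integer $\s\geq\s_0$, and let $C_0$ be a large multiple of $1+E(u_0)^{1/2}$. Let $C$ be the constant of Proposition~\ref{PROP:main}, and choose $\tau$ with $C\sqrt\tau\leq\frac12$. Suppose that the solution is smooth on $[0,t_1]$, with $t_1\leq\tau$. Put
\[
X(t)=\sup_{N\geq1}N^\s\|P_Nu(t)\|_{L^2(\T)},\qquad X_*=\sup_{0\leq t\leq t_1}X(t).
\]
By smoothness, $X_*$ is attained at some pair $(t_0,N)$. If $N<N_0$, then $X_*\les N_0^\s$.

Assume now that $N\geq N_0$ and $X_*\geq1$. The map $\widetilde u(t,x)=u(N^{-\al}t,x/N)$ is a solution with period $2\pi N$ and energy $\eps^2E(u_0)$. It satisfies \eqref{hyp} on $[0,N^\al t_1]$ with
\[
\be=N^{\frac12-\s}X_*=\|P_1\widetilde u(N^\al t_0)\|_{L^2}.
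\]
Here the bound $\be\leq C_0\eps$ follows from conservation of energy. Proposition~\ref{PROP:main} gives $X_*\leq CX(0)+\frac12X_*$.

In all cases, we conclude that $1+X_*\leq C_1(1+X(0))$. The constants $C_1$ and $\tau$ depend only on $s$, $\s$ and the conserved energy. We can therefore iterate, and obtain
\[
1+X(t)\leq C_1^{1+t/\tau}\big(1+X(0)\big)
\]
on the whole forward interval of existence. Since $\s>3$, Proposition~\ref{PROP:LWP} shows that this interval is $[0,\infty)$. Negative times follow from the symmetry $u(t)\mapsto-u(-t)$. As $|u|=1$, we have $1+X\sim\|u\|_{B^\s_{2,\infty}}$, which gives \eqref{growth}. Uniqueness and continuous dependence follow from the $L^2$ difference bound in Proposition~\ref{PROP:LWP}, the bounds \eqref{growth}, and interpolation.
\end{proof}

\end{document}
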